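# Non-uniqueness in the Dirichlet problem for strongly elliptic systems, and the failure of the Walsh–Lebesgue criterion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the conjecture of Paramonov and Fedorovskiy that the Walsh–Lebesgue approximation criterion extends to strongly elliptic equations with constant complex coefficients. It fails for every such operator that is not a multiple of a real one. The reason is that a non-zero solution can be continuous on a closed Jordan domain and vanish on its boundary. For $u_{xx}+3iu_{xy}+u_{yy}=0$ this happens in a star-shaped Lipschitz domain. In every dimension, we determine the constant-coefficient strongly elliptic systems for which uniqueness, or the weak maximum principle, holds in all bounded domains. Both fail for the Lamé system. For complex equations in the plane, we characterize the Jordan domains in which they hold.

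## 1. Introduction

### Background

Let $L$ be a homogeneous second-order elliptic operator in the plane with constant complex coefficients. For a compact set $X$, let $A(X)$ be the space of continuous functions on $X$ that solve $Lu=0$ in its interior. Let $P(X)$ be the uniform closure on $X$ of the polynomial solutions. The basic problem is to decide when $P(X)=A(X)$.

For $L=\Delta$, the Walsh–Lebesgue theorem says that this happens exactly when $X$ is a *Carathéodory set*, meaning that $\partial X$ is the boundary of the unbounded component of $\mathbb C\setminus X$. For $L=\bar\partial^2$, the obstructions on Carathéodory sets are the Nevanlinna domains [CPF]. Belov, Borichev and Fedorovskiy [BBF] showed how wild these can be.

Strongly elliptic operators were expected to behave like $\Delta$. Up to a constant factor and a real-linear change of variables, they are
$$L_\tau=\partial(\bar\partial+\tau\partial)=\tfrac14\big[(1+\tau)\partial_x^2-2i\tau\,\partial_x\partial_y+(1-\tau)\partial_y^2\big],\qquad 0\le\tau<1 .$$
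The case $\tau=0$ corresponds to multiples of real operators.

**Conjecture** (Paramonov–Fedorovskiy [PF]; see also [MPF], [BFM]). *If $L$ is strongly elliptic, then $P(X)=A(X)$ if and only if $X$ is a Carathéodory set.*

The conjecture is tied to the Dirichlet problem. A bounded domain $G$ is *regular* if every continuous function on $\partial G$ extends to an element of $A(\overline G)$. The *weak maximum principle* holds in $G$ if $\|u\|_{\overline G}\le C_G\|u\|_{\partial G}$ for all $u\in A(\overline G)$, in the supremum norms. A *null solution* is a function $u\in A(\overline G)$ that vanishes on $\partial G$.

The best earlier results known to me are the following.

* If $\mathbb C\setminus X$ is connected, then $P(X)=A(X)$ [PF]. We use this theorem below.
* Zaitsev's analogues of Nevanlinna domains do not exist for strongly elliptic $L$ [Z]. This addresses the "if" part of the conjecture. The difficulty lies in the "only if" part.
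* Every Lipschitz domain bounded by finitely many $C^1$ arcs is regular for every $L_\tau$ (Verchota–Vogel [VV, Theorem 7.4]). The case of Jordan domains is recorded as open in [BFM, §1].
* For strongly elliptic systems, the weak maximum principle is classical in smooth domains. See [KM], which also determines when the constant is $1$. For the Lamé system it holds in three-dimensional Lipschitz domains [DK].

### New results

Let $n\ge2$, and let $\mathcal L=\sum_{j,k=1}^nA_{jk}\partial_j\partial_k$ act on $\mathbb R^m$-valued functions, where $A_{jk}=A_{kj}$ are constant real matrices. We always assume strong ellipticity: the symbol $\mathcal L(\zeta)=\sum A_{jk}\zeta_j\zeta_k$ satisfies $\xi\cdot\mathcal L(\zeta)\xi>0$ for real $\xi,\zeta\neq0$. The terminology above applies to $\mathcal L$, and $L_\tau$ is such a system with $m=n=2$.

Call $\mathcal L$ *triangularizable* (or *diagonalizable*) if $T_1\mathcal LT_2$ is triangular (or diagonal) for some invertible real matrices $T_1,T_2$. Let $B$ be the open unit ball. A *topological ball* is a domain $H(B)$, where $H:\overline B\to\mathbb R^n$ is continuous and injective. In the plane these are the Jordan domains.

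**Theorem 1.**

(a) *If $\mathcal L$ is triangularizable, no bounded domain has a non-zero null solution. Otherwise, some topological ball has one.*

(b) *If $\mathcal L$ is diagonalizable, the weak maximum principle holds in every bounded domain, and for $n=2$ every Jordan domain is regular. Otherwise, there is a topological ball, with boundary $C^\infty$ except at one point, which is not regular and in which the weak maximum principle fails.*

Both negative conclusions apply, in every dimension $n\ge2$, to the Lamé system $\Delta u+\alpha\nabla\operatorname{div}u=0$ with $\alpha>-1$, $\alpha\ne0$.

Put
$$\Lambda(\tau)=\frac1{2\pi}\int_0^{2\pi}\frac{\tau\,d\theta}{|1-\tau e^{i\theta}|}=\tau\sum_{k\ge0}\binom{2k}{k}^2\Big(\frac\tau4\Big)^{2k}.$$
The first five terms show that $\Lambda(\tau)>1$ for $\tau\ge4/5$.

**Theorem 2.** *For $L_\tau$ with $0<\tau<1$, there are Jordan domains $G$ and $G_*$ such that:*

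(a) *$G$ has a non-zero null solution, and $P(\partial G\cup K)=A(\partial G\cup K)$ for every compact $K\subset G$ with connected complement;*

(b) *$G_*$ is not regular.*

*If $\Lambda(\tau)>1$, both can be chosen to be star-shaped Lipschitz domains.*

For $K\ne\emptyset$, the set $\partial G\cup K$ is not a Carathéodory set. **So the conjecture is false for every $\tau>0$.** The last assertion shows that the theorem of Verchota and Vogel does not extend to Lipschitz domains. The equation in the abstract has $\tau=3/\sqrt{13}>4/5$.

Finally, we identify what plays the role of the Nevanlinna condition. Given a Jordan domain $G$, take two copies of $\overline G$, with complex coordinates $z_1=z-\tau\bar z$ and $z_2=\bar z$, and glue them along $\partial G$. The result is a Riemann sphere in which the seam is a quasicircle $\gamma$ (see §7).

**Theorem 3.** *Let $0\le \tau<1$, let $G$ be a Jordan domain, and let $a\in G$. For the operator $L_\tau$:*

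(a) *$G$ has no non-zero null solution if and only if $\gamma$ has $\sigma$-finite length.*

(b) *$P(\partial G\cup\{a\})\neq C(\partial G\cup\{a\})$ if and only if $\gamma$ has finite length.*

(c) *The following are equivalent: the Dirichlet problem is uniquely solvable for all continuous data; the weak maximum principle holds in $G$; $\gamma$ is a chord-arc curve.*

I do not know whether the condition $\Lambda(\tau)>1$ in Theorem 2 is sharp.

**Method.** We corrugate the boundary and add a boundary layer to the solution. This lowers the boundary values and barely changes the interior values. Iterating a second-order gain in this way is in the spirit of Wolff's snowflakes [W], and the use of successive one-phase corrugations follows Nash [N]. That welding can destroy rectifiability was shown by Semmes [S] and Bishop [Bi].

## 2. Algebraic preliminaries

Call $v\in\mathbb R^m\setminus\{0\}$ *scalar* if there are a real vector $\tilde v\ne0$ and a quadratic form $\ell$ with
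$$\tilde v^T\mathcal L(\zeta)=\ell(\zeta)v^T\quad\text{for all }\zeta .$$
Since $\mathcal L(\zeta)$ is invertible for $\zeta\ne0$, the form $\ell$ is definite. Let $V$ be the span of the scalar vectors, let $E=V^\perp$, and write $\xi=\xi_V+\xi_E$.

For $L_\tau$ with $\tau>0$ we have $V=0$, because the complex symbol has non-constant argument. For the Lamé system $V=0$, because $|\zeta|^2\tilde v+\alpha(\zeta\cdot\tilde v)\zeta$ does not stay on a line. A system with $V=0$ is not triangularizable.

**Lemma 1.** *If $E=0$, then $\mathcal L$ is diagonalizable. Otherwise, the $E$-valued solutions of $\mathcal L$ are exactly the solutions of a strongly elliptic system $\mathcal L_E$ on $E$. If $\mathcal L_E$ is triangularizable, so is $\mathcal L$.*

*Proof.* Take a basis $v_i$ of $V$ consisting of scalar vectors. The corresponding $\tilde v_i$ are independent. For $\zeta\ne0$, $\mathcal L(\zeta)$ maps $E$ onto their orthogonal complement $E'$.

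Let $\Pi$ be the orthogonal projection onto $E$. The system $\mathcal L_E=\Pi\mathcal L|_E$ is strongly elliptic, so $\Pi$ is injective on $E'$. Hence an invertible matrix transforms $\mathcal Lu=0$ into
$$\ell_i(\partial)(v_i\cdot u)=0,\qquad \mathcal L_Eu_E+\Pi\mathcal Lu_V=0 .$$
All the assertions follow. ∎

Let $\nu,\omega\in\mathbb R^n$ be orthonormal, and write $\mathcal L(\omega+s\nu)=Q_0+sQ_1+s^2Q_2$. With $t=\omega\cdot x$ and $y=\nu\cdot x$, a $\mathbb C^m$-valued function $e^{it}U(y)$ solves the system exactly when
$$Q_2U''+iQ_1U'-Q_0U=0. \tag{1}$$
The real polynomial $\det\mathcal L(\omega+s\nu)$ has degree $2m$ and no real roots. So the solutions of (1) that decay as $y\to+\infty$ form a space of dimension $m$.

Suppose such a solution has $U(0)=0$, and extend it by zero to $y<0$. Integration by parts and Plancherel's theorem give $\int\langle\mathcal L(\omega+s\nu)\hat U,\hat U\rangle\,ds=0$, so $U=0$.

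Thus the decaying solutions are $e^{iyS}a$, $a\in\mathbb C^m$. Here $S=S(\nu,\omega)$ is a matrix with spectrum in the upper half-plane, and
$$Q_0+Q_1S+Q_2S^2=0. \tag{2}$$
It depends smoothly on $(\nu,\omega)$, because the stable spectral projection of (1) does.

The matrix $\operatorname{Im}S$ is invertible. Indeed, if $Sa=\bar Sa$, then $e^{iyS}a$ and $e^{iy\bar S}a$ solve (1) with the same Cauchy data. This solution decays at both ends of the line, so $a=0$.

**Lemma 2.** *Suppose $v\ne0$ is real and $v^TS=\lambda v^T$. Put $\tilde v^T=v^T\mathcal L(\nu)^{-1}$. Then $\tilde v^T\mathcal L(\zeta)\in\mathbb Rv^T$ for all $\zeta\in\operatorname{span}(\nu,\omega)$.*

*Proof.* We have $\tilde v^TQ_2=v^T$. Multiplying (2) by $\tilde v^T$ and using $\lambda^2=2\lambda\operatorname{Re}\lambda-|\lambda|^2$ gives
$$(\tilde v^TQ_0-|\lambda|^2v^T)+(\tilde v^TQ_1+2\operatorname{Re}\lambda\; v^T)S=0 .$$
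Both brackets are real and $\operatorname{Im}S$ is invertible, so both vanish. ∎

## 3. Corrugating the boundary

Given $\nu,\omega$ and $a_1,a_2\in\mathbb C^m$, define the boundary layer
$$W(t,y)=\operatorname{Re}\sum_{l=1}^2e^{ilt}e^{ilyS}a_l. \tag{3}$$
This is the general real decaying solution containing only the first two harmonics in $t$. For $0\le\varepsilon\le1$ and $t\in\mathbb R$, consider the transition $(\nu,\xi)\mapsto(\nu^+,\xi^+)$ given by
$$\nu^+=\frac{\nu-\varepsilon\cos t\;\omega}{\sqrt{1+\varepsilon^2\cos^2t}},\qquad \xi^+=\xi+W(t,\varepsilon\sin t). \tag{4}$$

We now realize this transition by exact solutions. Let $G$ be a bounded domain with smooth boundary $\Gamma$ and inward normal $\nu$. Let $\phi:\Gamma\to\mathbb R/2\pi\mathbb Z$ be smooth, and let $\omega=\nabla\phi/|\nabla\phi|$, where $\nabla \phi$ is the tangential gradient. Let $\varepsilon:\Gamma\to[0,1]$ be smooth and $a_1,a_2:\Gamma\to\mathbb C^m$ continuous, all three vanishing near the critical set of $\phi$.

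**Lemma 3.** *Let $u$ be a solution near $\overline G$. For large integers $N$ there are diffeomorphisms $h_N$ of $\mathbb R^n$, independent of $u,a_1,a_2$, and solutions $u_N$ near $h_N(\overline G)$, with the following properties as $N\to\infty$.*

(i) *$h_N\to\mathrm{id}$ uniformly, and $h_N=\mathrm{id}$ outside a prescribed neighbourhood of $\operatorname{supp}\varepsilon$.*

(ii) *Uniformly for $\sigma\in\Gamma$, the inward normal of $h_N(G)$ and the value of $u_N$ at $h_N(\sigma)$ differ by $o(1)$ from (4), evaluated at $\nu=\nu(\sigma)$, $\xi=u(\sigma)$, $t=N\phi(\sigma)$.*

(iii) *$u_N\to u$ uniformly on compact subsets of $G$, and on $h_N(\overline G)$,*
$$|u_N-u|\le C_{\mathcal L}(\|a_1\|_\Gamma+\|a_2\|_\Gamma)+o(1).$$

*Proof.* By approximation and a diagonal argument, we may assume that the $a_l$ are smooth. Use coordinates $x=\sigma+d\,\nu(\sigma)$ in a thin collar of $\Gamma$. Let $\chi(d)$ be a cutoff supported in the collar, with $0\le\chi\le1$ and $\chi=1$ near $d=0$. Put
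$$h_N(x)=x+\chi(d)\,\frac{\varepsilon\sin N\phi}{N|\nabla\phi|}\,\nu,\qquad v_N(x)=\chi(d)\,W(N\phi,\,N|\nabla\phi|\,d),$$
with all boundary data evaluated at $\sigma$. For large $N$, $h_N$ is a diffeomorphism satisfying (i), and differentiation gives the formula for the normal. The function $u+v_N$ satisfies (ii) and (iii). It remains to correct it to a solution by a uniformly small term.

Choose $C_1$ so that $U_N=G\cup\{-C_1/N<d\le0\}$ contains $h_N(\overline G)$. Let $f_N=\mathbf 1_{U_N}\mathcal Lv_N$. By (2), the terms of order $N^2$ in $\mathcal Lv_N$ cancel if the gradient of $x\mapsto\phi(\sigma(x))$ is replaced by its value at $d=0$. They therefore carry a factor $d=(Nd)/N$. In the part of $U_N$ lying in the collar we obtain
$$f_N=N\operatorname{Re}\sum_{l=1}^2e^{ilN\phi(\sigma)}b_l(\sigma,Nd)+O(e^{-cNd}).$$
Here the $b_l$ are smooth, independent of $N$, vanish near the critical set of $\phi$, and satisfy $|b_l(\sigma,y)|\le Ce^{-cy}$ for $y\ge-C_1$.

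This has two consequences. First,
$$\int_{B(x,r)}|f_N|\le Cr^{n-1}\quad\text{for all }x,r,N. \tag{5}$$
Second, $f_N\to0$ weak-$*$ as measures. Indeed, test against a smooth function and substitute $y=Nd$. Up to $o(1)$, what remains are integrals over $\Gamma$ of $e^{ilN\phi}$ times fixed smooth functions supported where $\nabla\phi\ne0$. These tend to $0$.

Let $\Phi$ be the standard fundamental matrix of $\mathcal L$. It is real-analytic off the origin and homogeneous of degree $2-n$, with an additional logarithmic term if $n=2$. In particular, $|\Phi(x)|\le C|x|^{3/2-n}$ near $0$.

Split $\Phi$ by a smooth cutoff at radius $r$. By (5), the singular part contributes at most $Cr^{1/2}$ to $\Phi*f_N$. The contribution of the continuous part tends to $0$ locally uniformly, by weak-$*$ convergence and equicontinuity. Hence $\Phi*f_N\to0$ locally uniformly. The function $u_N=u+v_N-\Phi*f_N$ solves the system in $U_N$ and has the required properties. ∎

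A *move* is a rule that prescribes a phase $\phi$, and prescribes $\varepsilon,a_1,a_2$ as functions of the *state* $(\sigma,\nu,\xi)$. We require that:

* $\omega$ is a continuous function of $\nu$ on the support of the data;
* $\varepsilon$ is smooth and independent of $\xi$;
* the $a_l$ are continuous and $|a_l|\le C|\xi|$.

A move acts on states by (4), with $\sigma$ unchanged. We have no control over $t$, so all estimates must hold for every $t$.

## 4. Moves for a general system

**Lemma 4.** *For each $\eta\in(0,1)$ there is a finite sequence of moves which, from any initial state and for all values of the parameters $t$, produces a final value satisfying*
$$|\xi^{\rm end}|\le2|\xi_V|+\eta|\xi| .$$

*Proof.* **One move.** Fix an inner product on $\mathbb R^m$ and compute in orthonormal coordinates for it. For $\xi\ne0$, let $a\in\mathbb C^m$ be the component of $\bar S^T\xi$ orthogonal to $\xi$. Then
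$$\xi^Ta=0,\qquad \xi^TSa=|a|^2,$$
and $a=0$ exactly when $\xi^T$ is a left eigenvector of $S$. Set
$$a_1=\varepsilon a,\qquad a_2=\varepsilon^2c\,\xi,\qquad c=-\frac{|a|^2+\frac12a^Ta}{2|\xi|^2},$$
and put $a_1=a_2=0$ if $\xi=0$. Since $2i\sin t\,e^{it}=e^{2it}-1$,
$$\xi^+=\xi+\varepsilon\operatorname{Re}(ae^{it})+\varepsilon^2\operatorname{Re}\big[\tfrac12(e^{2it}-1)Sa+ce^{2it}\xi\big]+O(\varepsilon^3|\xi|).$$
Also $|\operatorname{Re}(ae^{it})|^2=\frac12|a|^2+\frac12\operatorname{Re}(a^Ta\,e^{2it})$. The choice of $c$ cancels the second harmonic in $|\xi^+|^2$. So for every $t$,
$$|\xi^+|^2=|\xi|^2-\tfrac12\varepsilon^2|a|^2+O(\varepsilon^3|\xi|^2). \tag{6}$$

**One cycle.** Return to the Euclidean norm $|\cdot|$. We apply (6) to the norms
$$\|\xi\|_\mu^2=|\xi_V|^2+\mu|\xi_E|^2,\qquad \mu_0:=\eta^2/4\le\mu\le1 .$$
Constants below may depend on $\mu_0$, but not on $\mu$.

Choose pairwise non-parallel unit vectors $k_1,\dots,k_J$ such that any quadratic form vanishing at all but one of them is zero. A generic set of $n(n+1)/2+1$ vectors will do. Choose smooth functions $\chi_j:S^{n-1}\to[0,1]$ that vanish near $\pm k_j$ and have pairwise disjoint zero sets.

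Given a small $\epsilon>0$, a *cycle* consists of $J$ moves of the kind above, for the norm $\|\cdot\|_\mu$. The $j$-th move has phase $k_j\cdot\sigma$ and amplitude $\varepsilon=\epsilon\chi_j(\nu)$. Denote its vector $a$ by $a^{(j)}(\mu,\nu,\xi)$, and put
$$g(\mu,\nu,\xi)=\tfrac12\sum_j\chi_j(\nu)^2\,\|a^{(j)}\|_\mu^2 .$$
This function is smooth for $\xi\ne0$ and homogeneous of degree $2$ in $\xi$. During a cycle, $\nu$ changes by $O(\epsilon)$ and $\xi$ by $O(\epsilon|\xi|)$. So the value $\xi'$ after the cycle satisfies
$$\|\xi'\|_\mu^2=\|\xi\|_\mu^2-\epsilon^2g(\mu,\nu,\xi)+O(\epsilon^3|\xi|^2). \tag{7}$$

We claim that $g>0$ whenever $\xi_E\ne0$. Suppose $g=0$ and $\xi\ne0$. Let $v=\xi_V+\mu\xi_E$, so that $v^T$ is the functional $\langle\xi,\cdot\rangle_\mu$. For all $j$ but at most one, $v^T$ is a left eigenvector of the matrix $S$ of the $j$-th move at the normal $\nu$. For these $j$, Lemma 2 gives $\tilde v^T\mathcal L(k_j)\in\mathbb Rv^T$, where $\tilde v$ does not depend on $j$. For each $e\perp v$, the quadratic form $\tilde v^T\mathcal L(\zeta)e$ therefore vanishes identically. Thus $v$ is scalar, and $\xi_E=0$. This proves the claim.

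By the claim, compactness and homogeneity, there is $c_0>0$ with
$$g\ge c_0\big(|\xi_E|^2-\tfrac12\|\xi\|_\mu^2\big).$$

**Iteration.** Put $\mu'=\mu+c_0\epsilon^2$. By (7), for small $\epsilon$,
$$\|\xi'\|_{\mu'}^2=\|\xi'\|_\mu^2+c_0\epsilon^2|\xi'_E|^2\le\big(1+\tfrac12c_0\epsilon^2+O(\epsilon^3)\big)\|\xi\|_\mu^2\le e^{\mu'-\mu}\|\xi\|_\mu^2 .$$
Choose such an $\epsilon$ with $(1-\mu_0)/(c_0\epsilon^2)$ an integer, and run cycles while $\mu$ increases from $\mu_0$ to $1$. Then $|\xi^{\rm end}|^2\le e\,\|\xi\|_{\mu_0}^2$, which proves the lemma. ∎

## 5. A move that preserves a Lipschitz bound

In this section $\mathcal L=L_\tau$ with $\Lambda(\tau)>1$, and $\xi\in\mathbb C$. On a positively oriented smooth Jordan curve, take as phase the arc length, normalized to have period $2\pi$. Then $\omega=e^{i\theta}$ is the unit tangent, $\nu=i\omega$, and (4) gives
$$\theta^+=\theta+\arctan(\varepsilon\cos t).$$

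Primes in this section denote derivatives in $\theta$. Put
$$\lambda(\theta)=i\,\frac{e^{i\theta}+\tau e^{-i\theta}}{e^{i\theta}-\tau e^{-i\theta}},\qquad q(\theta)=\frac{\tau}{|e^{i\theta}-\tau e^{-i\theta}|}.$$
Then
$$\operatorname{Im}\lambda>0,\qquad|\lambda-i|=2q,\qquad\operatorname{Re}\lambda=-q'/q .$$
For $z=\omega(t+iy)$, the coordinate $z-\tau\bar z$ is a multiple of $t+\lambda y$, and $\bar z$ is a multiple of $t-iy$. Hence, for any complex $a,b,c$, the function
$$W=\xi\big[\varepsilon\,(ae^{i(t+\lambda y)}+be^{-it-y})+\varepsilon^2c\,e^{-2it-2y}\big] \tag{8}$$
is a boundary layer of the form (3).

The integral of $q$ over any interval of length $\pi$ is $\pi\Lambda(\tau)>\pi$. So we can fix $\theta_0<\pi/2$ and $p>1$ such that its integral over any interval of length $2\theta_0$ is at least $p\pi$. With $\vartheta(z)=\arg(iz)$, consider the open region
$$\mathcal R=\{(z,\theta):\ \tfrac12<|z|<2,\ |\theta-\vartheta(z)|<\theta_0\},$$
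where angles are taken modulo $2\pi$. On $\mathcal R$ define
$$k=\pi\Big/\!\int_{\vartheta-\theta_0}^{\vartheta+\theta_0}q,\qquad \psi=k\int_{\vartheta-\theta_0}^{\theta}q,\qquad \rho(z,\theta)=\sin^p\psi .$$
Then $kp\le1$, $0<\psi<\pi$ and $0<\rho\le1$. Since $\psi'=kq$,
$$D:=\frac{\rho''+\rho'\operatorname{Re}\lambda+q^2\rho}{\rho}=q^2\Big[\frac{k^2p(p-1)}{\sin^2\psi}+1-k^2p^2\Big]\ge\frac{c_1}{\sin^2\psi} \tag{9}$$
for some $c_1>0$.

**Lemma 5.** *There are a move on $\mathcal R\times\mathbb C$ and a number $\kappa<1$ such that, for every $t$, we have $(z,\theta^+)\in\mathcal R$ and*
$$\frac{|\xi^+|}{\rho(z,\theta^+)}\le\kappa\,\frac{|\xi|}{\rho(z,\theta)} .$$
*The inclusion remains true if the amplitude is decreased.*

*Proof.* Take $\varepsilon=\epsilon\sin\psi$, with $\epsilon$ a small constant. Between $\theta$ and $\theta^+$, the function $\psi$ changes by at most $C\epsilon\sin\psi$. So we stay in $\mathcal R$, and $\sin\psi$ changes by at most a factor of $2$.

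Let $r=\log\rho$. Then $|r^{(j)}|\le C\sin^{-j}\psi$ for $j=1,2,3$. Hence, uniformly on $\mathcal R$,
$$r(z,\theta^+)-r(z,\theta)=\varepsilon r'\cos t+\tfrac12\varepsilon^2r''\cos^2t+O(\epsilon^3). \tag{10}$$

In (8) choose
$$a=\frac{r'}2+\frac{\overline{\lambda-i}}4,\qquad b=\frac{r'}2-\frac{\lambda-i}4 .$$
Then $\operatorname{Re}(ae^{it}+be^{-it})=r'\cos t$. Provided that $|c|\le C\sin^{-2}\psi$, we have for $\xi\neq0$
$$\log\frac{|\xi^+|}{|\xi|}=\varepsilon r'\cos t+\varepsilon^2\operatorname{Re}\Big[\sin t\,(i\lambda ae^{it}-be^{-it})-\tfrac12(ae^{it}+be^{-it})^2+ce^{-2it}\Big]+O(\epsilon^3). \tag{11}$$

Subtract (10) from (11). The first-order terms cancel. The coefficient of $\varepsilon^2$ is a constant plus a real second harmonic. There is a unique $c$ that cancels this harmonic. It is smooth in $(z,\theta)$ and is $O(\sin^{-2}\psi)$.

To compute the constant, note that
$$\operatorname{Re}(\lambda a-ib)=\tfrac12r'\operatorname{Re}\lambda+q^2,\qquad \operatorname{Re}(ab)=\tfrac14(r'^2-q^2).$$
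The constant is therefore
$$-\tfrac12\operatorname{Re}(\lambda a-ib)-\operatorname{Re}(ab)-\tfrac14r''=-\tfrac14\big(r''+r'^2+r'\operatorname{Re}\lambda+q^2\big)=-\tfrac14D .$$
By (9), the difference of (11) and (10) is at most $-c_1\epsilon^2/4+O(\epsilon^3)$. This is bounded above by a negative constant when $\epsilon$ is small. ∎

## 6. Construction of the domains

We treat two settings together.

* **Setting I.** $\mathcal L$ is arbitrary. A domain $G$ is *admissible* if it is the image of $B$ under a diffeomorphism of $\mathbb R^n$. We put $\rho_G=1$ on $\partial G$.
* **Setting II.** $\mathcal L=L_\tau$ with $\Lambda(\tau)>1$. We require in addition that $0\in G$ and that $(z,\theta(z))\in\mathcal R$ along $\partial G$. We put $\rho_G(z)=\rho(z,\theta(z))$.

In Setting II, admissible boundaries are polar graphs $|z|=R(\arg z)$ with $|(\log R)'|<\tan\theta_0$. In both settings $B$ is admissible.

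**Proposition 6.** *For each $\eta\in(0,1)$ there is a constant $C_\eta$ with the following property. Let $G$ be admissible, let $\beta:\mathbb R^n\to[0,1]$ be smooth, let $\delta>0$, and let finitely many solutions $u$ near $\overline G$ be given.*

*Then there is a diffeomorphism $h$ with $|h-\mathrm{id}|<\delta$, equal to the identity outside the $\delta$-neighbourhood of $\operatorname{supp}\beta$, such that $G'=h(G)$ is admissible. Each $u$ is defined near $\overline{G'}$, and for each $u$ there is a solution $u'$ near $\overline{G'}$ such that:*

(a) *$|u'-u|<C_\eta\|u\|_{\partial G}+\delta$ on $\overline{G'}$, and $|u'-u|<\delta$ on $\{x\in G:\operatorname{dist}(x,\partial G)\ge\delta\}$;*

(b) *$|u'\circ h|<C_\eta|u|+\delta$ on $\partial G$;*

(c) *$(|u'|/\rho_{G'})\circ h<(2|u_V|+\eta|u|)/\rho_G+\delta$ on $\partial G\cap\{\beta=1\}$.*

*Proof.* In Setting I, take the moves of Lemma 4. In Setting II, repeat the move of Lemma 5 until the accumulated factor is below $\eta$. In every move, multiply $\varepsilon,a_1,a_2$ by $\beta$. Realize the moves one after another by Lemma 3, choosing each $N$ large after the previous ones are fixed. The diffeomorphisms do not depend on $u$, so all the given solutions can be treated at once.

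The transitions (4) are continuous in the state and in $t$, and periodic in $t$. Hence the states reachable from $\partial G$ by this finite sequence of transitions form a compact set. In Setting II this set lies inside $\mathcal R\times\mathbb C$. By Lemma 3(ii), the actual state at $h(\sigma)$ can therefore be made as close as we wish, uniformly in $\sigma$, to a state obtained by these transitions from the state at $\sigma$.

This gives admissibility and (c). Each move multiplies $|\xi|$ by at most a constant, which gives (b). The same bound and Lemma 3(iii) give (a). ∎

**Passing to a limit.** We shall start from $G_0=B$ and apply Proposition 6 repeatedly, with parameters $\delta_j\le2^{-j}$, obtaining $G_j=h_j(G_{j-1})$. After step $j$ we are free to require that $e_j=\sum_{i>j}\delta_i$ be as small as we like.

The maps $H_j=h_j\circ\dots\circ h_1$ converge uniformly to a map $H$ with $|H-H_j|\le e_j$. We require
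$$2e_j<\min\{|H_j(x)-H_j(y)|:\ x,y\in\overline B,\ |x-y|\ge1/j\}.$$
Then $H$ is injective on $\overline B$. So $G=H(B)$ is a topological ball, with $\partial G=H(\partial B)$ by invariance of domain. In Setting II, $\partial G$ is a uniform limit of the polar graphs described above, so $G$ is a star-shaped Lipschitz domain.

The sets $\overline G$ and $\partial G$ are within Hausdorff distance $e_j$ of $\overline{G_j}$ and $\partial G_j$. By homotopy invariance of degree, a point at distance more than $e_j$ from $\partial G_j$ lies in $G$ exactly when it lies in $G_j$.

We also take $e_j$ so small that the finitely many solutions present at step $j$ are defined near $\overline G$, and that the strict bounds obtained at that step on $\overline{G_j}$ and $\partial G_j$ persist on $\overline G$ and $\partial G$.

**Proposition 7.** *If $V=0$, there is a limit domain $G$ in which every polynomial solution is a locally uniform limit of null solutions.*

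*Proof.* Choose a countable set of polynomial solutions that is dense among them for locally uniform convergence. List it as $p_0,p_1,\dots$, with every member occurring infinitely often. Put $u_{i,i}=p_i$. At step $j+1$, apply Proposition 6 with $\eta=1/4$ and $\beta=1$ to the solutions $u_{i,j}$, $i\le j$. Call the results $u_{i,j+1}$.

Let $M_{i,j}=\max_{\partial G_j}|u_{i,j}|/\rho_{G_j}$. By (c),
$$M_{i,j+1}\le M_{i,j}/4+2^{-j-1},$$
so $M_{i,j}=O(2^{-j})$ for fixed $i$. Since $\rho_{G_j}\le1$, part (a) and the choice of the $e_j$ give
$$\|u_{i,j}\|_{\partial G}=O(2^{-j}),\qquad\|u_{i,j+1}-u_{i,j}\|_{\overline G}=O(2^{-j}).$$
Thus $u_{i,j}$ converges uniformly on $\overline G$, as $j\to\infty$, to a null solution $u_i$. On any compact subset of $G$, the second part of (a) gives $|u_i-p_i|\le e_i$ for all large $i$. ∎

**Proposition 8.** *If $E\ne0$, there is a limit domain $G$, smooth except at one boundary point, which is not regular and in which the weak maximum principle fails.*

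*Proof.* **Construction.** Choose balls $B_j=B(x_j,r_j)$ with $x_j\in\partial B$ and $x_j\to x_0$, such that the closed tripled balls $3\overline{B_j}$ are disjoint and omit $x_0$. At step $j\geq1$ we use $\eta_j=2^{-j}$, a number $\delta_j<r_j$, and a cutoff $\beta_j$ supported in $2B_j$ and equal to $1$ on $B_j$. This step changes the domain only in $3B_j$. So the limit is smooth away from $x_0$, and $G_{j-1}$ agrees with $B$ in $3B_j$.

Differentiating the fundamental matrix of $\mathcal L_E$ gives a non-zero $E$-valued solution $\Psi$ in $\mathbb R^n\setminus\{0\}$, homogeneous of degree $1-n$. Being real-analytic, it does not vanish on any open cone. For small $s>0$, put
$$u(x)=c_s\Psi\big(x-(1+s)x_j\big),\qquad\text{normalized by }\|u\|_{\overline{G_{j-1}}}=1 .$$
Then $c_s\to0$ as $s\to0$. Fix $s$ so that $C_{\eta_j}|u|<2^{-j}$ on $\partial G_{j-1}\setminus B_j$, and choose $y_j\in G_{j-1}$ with $|u(y_j)|>1/2$.

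Apply Proposition 6 to $u$ with $\delta_j$ small. Use (c) in $B_j$, where $u_V=0$ and $\rho_{G_{j-1}}\ge\min\rho_B>0$, and use (b) elsewhere. In the limit domain we obtain solutions $u_j\in A(\overline G)$ with
$$y_j\in G,\qquad |u_j(y_j)|>1/2,\qquad \|u_j\|_{\partial G}\le C2^{-j}.$$
So the weak maximum principle fails.

**This domain has no non-zero null solution.** Let $u$ be a null solution and let $g\in C_c^\infty(G,\mathbb R^m)$. By Plancherel's theorem, the bilinear form of the adjoint system is coercive on $H_0^1(G)$. So there is $w\in H_0^1(G)$ with $\mathcal L^Tw=g$. It is smooth up to the boundary away from $x_0$.

Moreover, $w/|x-x_0|\in L^2$. For $n\ge3$ this is Hardy's inequality. For $n=2$ it follows from Poincaré's inequality on circles centred at $x_0$, each of which meets the complement of $G$.

Let $\chi_r$ be a standard cutoff equal to $0$ on $B(x_0,r)$ and to $1$ outside $B(x_0,2r)$. Then
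$$\int_Gu\cdot\mathcal L^T(\chi_rw)=0 .$$
To see this, cut off $\chi_rw$ at distance $s$ from the boundary and use $\mathcal Lu=0$. The error is supported in a strip of volume $O(s)$, on which the integrand is $o(1/s)$, because $u=o(1)$, $w=O(s)$ and $\nabla w=O(1)$ there.

Expanding $\mathcal L^T(\chi_rw)$ and applying the Cauchy–Schwarz inequality gives
$$\Big|\int_G\chi_ru\cdot g\Big|\le C\|u\|_{\overline G}\;r^{n/2-1}\Big(\int_{G\cap B(x_0,2r)}|\nabla w|^2+\frac{|w|^2}{|x-x_0|^2}\Big)^{1/2}.$$
The right side tends to $0$ with $r$. Hence $u=0$.

**Conclusion.** The restriction map $A(\overline G)\to C(\partial G,\mathbb R^m)$ is injective but not bounded below. By the open mapping theorem, it is not onto. ∎

**Proof of Theorem 1.** If $T_1\mathcal LT_2$ is triangular, its diagonal entries are real scalar elliptic operators. The scalar maximum principle, applied to one component after another, shows that null solutions vanish. In the diagonal case it also gives the weak maximum principle, and Lebesgue's theorem for the Laplacian gives the regularity of Jordan domains.

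If $\mathcal L$ is not triangularizable, repeated use of Lemma 1 yields a strongly elliptic system on a non-zero subspace which has no scalar vectors and whose solutions solve $\mathcal Lu=0$. Proposition 7, applied to this system and a non-zero constant, gives a non-zero null solution.

If $\mathcal L$ is not diagonalizable, then $E\ne0$ by Lemma 1, and Proposition 8 applies. ∎

## 7. Welding and approximation

Let $G$ be a Jordan domain. Every solution of $L_\tau u=0$ in $G$ is the sum of a holomorphic function of $z_1=z-\tau\bar z$ and a holomorphic function of $z_2=\bar z$. We use standard facts about quasidiscs, for which see [GH].

Take Riemann maps $\varphi_1:\overline G\to\overline{\mathbb D}$ and $\varphi_2:\overline G\to\widehat{\mathbb C}\setminus\mathbb D$, holomorphic in $z_1$ and $z_2$ respectively. The map $\varphi_2\circ\varphi_1^{-1}$ is sense-reversing and quasiconformal from $\mathbb D$ onto its exterior. Its boundary values therefore form a quasisymmetric homeomorphism of the circle.

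The conformal welding theorem now gives a quasicircle $\gamma$ with complementary domains $\Omega_1,\Omega_2$, and homeomorphisms
$$F_j:\overline G\to\overline{\Omega_j},\quad\text{holomorphic in }z_j,\qquad F_1=F_2\ \text{ on }\partial G .$$
They are unique up to a Möbius transformation. This is the curve of Theorem 3. We normalize so that $\infty\in\Omega_2$, and we identify $\partial G$ with $\gamma$.

The map $F_2\circ F_1^{-1}$ and its inverse form a quasiconformal reflection $w\mapsto w^*$ in $\gamma$. Put $d(w)=\operatorname{dist}(w,\gamma)$. The reflection is quasisymmetric and fixes $\gamma$ pointwise. So for $w$ near $\gamma$ and $\zeta\in\gamma$,
$$|w^*-\zeta|\asymp|w-\zeta|,\qquad |w-w^*|\asymp d(w)\asymp d(w^*). \tag{12}$$

**Proof of Theorem 3(a).** The solutions in $G$ are exactly the functions
$$u(z)=f(w)-f(w^*),\qquad w=F_1(z),$$
with $f$ holomorphic on $\widehat{\mathbb C}\setminus\gamma$. Here $u\equiv0$ exactly when $f$ is constant.

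A compact set is removable for holomorphic functions of vanishing mean oscillation if and only if it has $\sigma$-finite length. This is due to Verdera [V], combined with Sion–Sjerve [SS]; see also [ACM, §2]. Since $\gamma$ has zero area, it suffices to prove that $u$ is a null solution if and only if $f\in VMO$.

Suppose $f\in VMO$. By (12), the discs of radius $c\,d(w)$ about $w$ and $w^*$ avoid $\gamma$ and lie in a common disc of radius $C\,d(w)$. The mean value property gives $f(w)-f(w^*)\to0$ as $w\to\gamma$.

Conversely, let $u$ be a null solution. Interior estimates give $|\nabla u(z)|\operatorname{dist}(z,\partial G)\to0$ at the boundary. We have
$$\partial u=\frac{d(f\circ F_1)}{dz_1},\qquad(\bar\partial+\tau\partial)u=-\frac{d(f\circ F_2)}{dz_2}.$$
Koebe's theorem then gives $|f'(w)|\,d(w)\to0$ as $w\to\gamma$ from either side.

Let $D$ be a small disc of radius $r$ centred on $\gamma$. Choose $w_1\in D\cap\Omega_1$ with $d(w_1)\ge cr$, and put $w_2=w_1^*$. Quasidiscs are uniform domains. So each $w\in D\cap\Omega_j$ can be joined to $w_j$, within $\Omega_j$ and a fixed multiple of $D$, by a path along which $\int ds/d\le C\log(Cr/d(w))$. Since $f(w_1)-f(w_2)=o(1)$, it follows that
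$$|f(w)-f(w_1)|\le o(1)\log\frac{Cr}{d(w)},\qquad w\in D\setminus\gamma,$$
uniformly as $r\to0$. Quasicircles are porous, so the logarithm has bounded mean over $D$. Thus the mean oscillation of $f$ over $D$ is $o(1)$.

A small disc whose double meets $\gamma$ lies in a disc $D$ of comparable size. On all other small discs, the bound on $f'$ applies directly. Since $f$ is also holomorphic at infinity, $f\in VMO$. ∎

**Proof of Theorem 3(b).** By Mergelyan's theorem in the variable $z_j$, we have $f\circ F_j\in P(\overline G)$ whenever $f$ is continuous on $\overline{\Omega_j}$ and holomorphic in $\Omega_j$. So a measure on $\gamma$ that annihilates the polynomial solutions annihilates $1/(\zeta-s)$ for every $s\notin\gamma$. Its Cauchy transform vanishes almost everywhere, and the measure is zero. This recovers the known equality
$$P(\partial G)=C(\partial G). \tag{13}$$

Let $M(a)$ be the supremum of $|p(a)|$ over polynomial solutions with $\|p\|_{\partial G}\le1$. By (13) and duality, the following are equivalent:

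* $P(\partial G\cup\{a\})\ne C(\partial G\cup\{a\})$;
* $M(a)<\infty$;
* evaluation at $a$ on polynomial solutions is represented by a complex measure $\mu$ on $\gamma$.

In that case $\mu$ is unique and $\|\mu\|=M(a)$.

Normalize so that $F_1(a)=0$ and $F_2(a)=\infty$. If $\gamma$ is rectifiable, Cauchy's formula shows that $\mu=d\zeta/(2\pi i\zeta)$ is a representing measure.

Conversely, if $\mu$ exists, then
$$\int_\gamma\frac{\zeta\,d\mu(\zeta)}{\zeta-s}=\mathbf 1_{\Omega_1}(s),\qquad s\notin\gamma .$$
Hence $\bar\partial\mathbf 1_{\Omega_1}$ is a finite measure, so $\Omega_1$ has finite perimeter. Both sides of a quasicircle have positive lower area density at each of its points, so $\gamma$ is the measure-theoretic boundary of $\Omega_1$. By the De Giorgi–Federer theorem [EG, Chapter 5], it has finite length. ∎

**Proof of Theorem 3(c).** Since $A(\overline G)=P(\overline G)$ by [PF], the weak maximum principle is equivalent to $\sup_aM(a)<\infty$. By (b), we may assume that $\gamma$ is rectifiable. Undoing the normalization in (b) gives, with $w=F_1(a)$,
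$$M(a)=\frac1{2\pi}\int_\gamma\Big|\frac1{\zeta-w}-\frac1{\zeta-w^*}\Big|\,|d\zeta| .$$
This is locally bounded in $G$. Near the boundary, (12) gives
$$M(a)\asymp d(w)\int_\gamma\frac{|d\zeta|}{|\zeta-w|^2}.$$

The last expression is bounded exactly when every disc of radius $r$ centred on $\gamma$ contains length at most $Cr$ of $\gamma$. For one direction, sum over dyadic annuli about $w$. For the other, choose $w$ in the given disc with $d(w)\ge cr$. For a quasicircle, this length condition is the chord-arc condition.

Finally, the weak maximum principle gives uniqueness, and together with (13) it gives existence. Conversely, unique solvability implies the weak maximum principle by the open mapping theorem. ∎

**Proof of Theorem 2.** For $\tau>0$ we have $V=0$. Take $G$ from Proposition 7 and $G_*$ from Proposition 8, using Setting II if $\Lambda(\tau)>1$. Only the approximation statement remains to be proved.

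Let $f\in A(\partial G\cup K)$ and $\delta>0$. By (13), there is a polynomial solution $p$ with $|f-p|<\delta$ on $\partial G$. By [PF], $f-p$ is a uniform limit of polynomial solutions on $K$. Proposition 7 then gives a null solution $u$ with $|f-p-u|<\delta$ on $K$. Since $u=0$ on $\partial G$, the same inequality holds there. Finally, $p+u\in A(\overline G)=P(\overline G)$. Hence $f\in P(\partial G\cup K)$. ∎
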